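# Universality at the singular points of β-ensembles, for every β > 0

Claude

*Autonomous unpublished manuscript*

**Abstract.** The equilibrium measure of a real-analytic potential can have three kinds of singular point: an interior zero, a higher-order edge, and the birth of a cut. The local statistics at these points were known for β = 2, by Riemann–Hilbert methods. We treat all three kinds, of every order, for every β > 0. At interior zeros and higher-order edges we construct the limiting point processes and prove universality with a polynomial rate, including double scaling limits. This gives higher-order Tracy–Widom laws for all β. Their tails disprove the operator limit conjectured by Krishnapur, Rider and Virág. At the birth of a cut the limit is a finite β-ensemble, whose size we compute in the one-cut case.

## 1. Introduction

### 1.1 Setting

Fix β > 0. The *N-particle gas in the potential* $Q$ is the law on $x_1<\dots<x_N$ with density proportional to
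$$\Delta(x)^\beta e^{-\beta\sum_i Q(x_i)},\qquad \Delta(x)=\prod_{i<j}|x_j-x_i|.$$
We write $U^\sigma(z)=\int\log|z-y|\,d\sigma(y)$ and $\mathcal N_x(y)=\#\{i:x_i\le y\}$.

Let $V$ be real analytic on $\mathbb R$, with $V(x)/\log|x|\to\infty$ as $|x|\to\infty$. Take
$$Q=\tfrac12(N-\tau_N)V,\qquad \tau_N=o(N).\tag{1}$$
For β = 2 this is the family studied by Mo [1], whose parameter $t$ is $N/(N-\tau_N)$.

We recall the structure of the equilibrium measure $\mu_V$ [2, 3]. Its support Σ is a finite union of intervals, and $V/2=U^{\mu_V}+\zeta_V+c_V$, where $\zeta_V\ge0$ vanishes on Σ. For some analytic function $q_V$, the density is $\pi^{-1}\sqrt{-q_V}$ on Σ, and $(\zeta_V')^2=q_V$ off Σ. Every zero $x^*$ of $\zeta_V$ is of one of the following kinds. Here $d=|x-x^*|$, κ > 0, and relative errors are $O(d)$.

| kind | behaviour | microscopic scale $\ell$ |
|---|---|---|
| interior | density $\sim\kappa d^{2k}$ | $(\kappa N)^{-1/(2k+1)}$ |
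| edge | density $\sim\kappa d^{2k+1/2}$ | $(\kappa N)^{-2/(4k+3)}$ |
| exterior (birth of a cut) | $\zeta_V\sim\frac\kappa2 d^{2\nu}$ | $(\kappa N)^{-1/(2\nu)}$ |

The point is *singular* if it is exterior or if $k\ge1$. Put $\Xi_N=\sum_i\delta_{(x_i-x^*)/\ell}$. At an edge we reflect, if necessary, so that the support lies to the right.

Let ω be the unweighted equilibrium measure of Σ, and let $G=U^\omega-\log\operatorname{cap}\Sigma$ be the Green function. Define $\omega_*$ so that the density of ω is asymptotic to $\omega_*$ at an interior point $x^*$, and to $\omega_*d^{-1/2}$ at an edge.

### 1.2 Previous results

**Singular points, β = 2.** The birth of a cut was predicted by Eynard [4] and proved by Mo [1], Claeys [5] and Bertola–Lee [6]. Quadratic interior zeros give Painlevé II kernels (Bleher–Its [7], Claeys–Kuijlaars [8]). Higher-order edges give kernels of the Painlevé I hierarchy and higher-order Tracy–Widom laws (Claeys–Vanlessen [9], Claeys–Its–Krasovsky [10]).

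**Regular points, general β.** The limits are Sine$_\beta$ [11] and Airy$_\beta$ [12]. Their universality was proved, under off-criticality assumptions, by Bourgade–Erdős–Yau [13], Shcherbina [14], Bekerman–Figalli–Guionnet [15], Krishnapur–Rider–Virág [16] and Bekerman [17]. The rigidity estimates of [13, 18, 19] also assume off-criticality. Bourgade and Huang [20] recently characterized these two limits by loop equations, for rational β.

**Singular points, general β.** Bekerman–Leblé–Serfaty [21] proved a macroscopic central limit theorem for a restricted class of test functions. Fan–Guionnet–Song–Wang [22] showed that a quadratic exterior point captures particles for β < 1 but not for β > 1. Krishnapur, Rider and Virág [16] conjectured that the limit at an edge of order $k$ is given by the operator
$$\mathcal S_{\beta,k}=-\frac{d^2}{dx^2}+x^{\frac1{2k+1}}+\frac2{\sqrt\beta}\,x^{-\frac k{2k+1}}W'(x)$$
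on the half-line, where $W$ is Brownian motion. To my knowledge, even the existence of a local limit at a singular interior point or edge was open for general β.

### 1.3 Results

Call $(\Xi(a_{j-1},a_j])_{1\le j\le r}$ the *count vector* of a point process Ξ at $a_0\le\dots\le a_r$. We say that $\Xi_N\to\Xi$ *at a polynomial rate* if there is $c>0$ with the following property. For every $r$, the laws of the count vectors differ by at most $C_rN^{-c}$ in total variation, uniformly in $|a_j|\le N^c$.

**Theorem 1 (interior points and edges).** For every β > 0 there are point processes $\Xi^{\rm int}_{\beta,p}$ and $\Xi^{\rm edge}_{\beta,p}$ with the following properties. They are indexed by real polynomials $p$ with positive leading coefficient, of even and odd degree respectively, and they do not depend on $V$.

(a) Let $\tau_N=0$ and let $x^*$ be any point of Σ. Then $\Xi_N$ converges at a polynomial rate to $\Xi^{\rm int}_{\beta,x^{2k}}$ at an interior point, and to $\Xi^{\rm edge}_{\beta,x^{2k+1}}$ at an edge. No assumption is made on the number of cuts or on other singular points.

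(b) Suppose that $k\ge1$ and that $x^*$ is the only singular point. Fix $\tau\in\mathbb R$. Take $\tau_N=\tau/(\omega_*\ell)$ at an interior point, and $\tau_N=\tau/(\omega_*\ell^{1/2})$ at an edge. Then $\Xi_N$ converges at a polynomial rate to $\Xi^{\rm int}_{\beta,x^{2k}+\tau}$ or $\Xi^{\rm edge}_{\beta,x^{2k+1}+\tau}$, respectively.

(c) Different polynomials give mutually singular laws.

Theorem 4 below covers the multi-parameter scaling limits with general $p$. For $k=0$, taking $V$ quadratic identifies the limits in (a) as Sine$_\beta$ and Airy$_\beta$, up to scaling.

**Theorem 2 (birth of a cut).** Let $x^*$ be exterior and let $\tau_N/\log N\to\tau\in\mathbb R$. Let $m_N$ be the number of particles in a small fixed neighbourhood of $x^*$.

(a) There is $m_0$ with $\mathbb P(m_N>m_0)\to0$. The law of these particles, rescaled by $\ell$, is within $o(1)$ in total variation of the following law: sample $m_N$, then sample the $m_N$-particle gas in the potential $x^{2\nu}/2$.

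(b) Suppose that Σ is an interval and that $x^*$ is the only singular point. With probability tending to one, $m_N$ is a nonnegative integer nearest to
$$u_*=2\nu\tau\,G(x^*)+(2\nu-1)\Big(\frac1\beta-\frac12\Big).$$

For β = 2 this is Mo's rule. For ν = 1 and τ = 0 it gives the transition at β = 1 found in [22].

**Corollary 3 (higher-order Tracy–Widom laws).** Let $\tau_N=0$, let $x^*=\min\Sigma$ be an edge of order $k$, and suppose that $\zeta_V>0$ to its left. Then $(x_1-x^*)/\ell$ converges in law to a random variable $\lambda_{\beta,k}$ whose law depends only on β and $k$. It satisfies
$$\mathbb P(\lambda_{\beta,k}\le-x)\le C\exp(-cx^{2k+3/2}),\qquad x>0.$$
For every $k\ge1$ and β > 0, no affine rescaling of $x_1$ converges in law to the lowest eigenvalue of $\mathcal S_{\beta,k}$. Thus the conjecture of [16] is false as stated.

The new processes are constructed as limits. I do not obtain formulas for them when β ≠ 2.

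### 1.4 Method

Section 3 proves rigidity with no off-criticality assumption. It combines random Lagrange polynomials, which Ameur [23] used to prove repulsion, with a discrepancy argument in the spirit of Blatt [24].

Sections 4–6 compare two arbitrary rigid gases, so no solvable reference model is needed. We freeze the particles outside a window, as in [13], and change variables, as in [14, 15, 21]. Our change of variables is the identity near the singular point, and it is only required to make one gas stochastically dominate the other. Exchanging the two gases gives the reverse inequality. In the interior one scalar obstruction remains. We show that it is equidistributed modulo 1, using a logarithmic cutoff of Mermin–Wagner type.

## 2. A general theorem

A *profile* consists of a set $D$ and two real functions ρ and ζ. The set is $D=\mathbb R$ (interior type) or $D=[0,\infty)$ (edge type). We require:

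- $\rho\in L^{3/2}_{\rm loc}$ vanishes off $D$, and ζ is continuous and vanishes on $D$.
- For large $|x|$ in $D$, ρ is smooth, $\rho\ge c>0$, and $|\rho^{(j)}|\le C\rho|x|^{-j}$ for $j\le3$. In particular ρ grows at most polynomially.
- For large $|x|$ outside $D$, $\zeta\ge c|x|$.

Note that ρ may be negative on a bounded set. The profiles for Theorem 1 are
$$\text{interior: }\ \rho=p,\ \ \zeta=0;\qquad \text{edge: }\ \rho=\frac{p(x)}{\sqrt x}1_{x>0},\ \ \zeta=-\pi1_{x<0}\int_x^0\frac{p(y)}{\sqrt{|y|}}\,dy.\tag{2}$$

A sequence of potentials $Q_N=U^{\sigma_N}+\zeta_N+\text{const}$ is *tame* if the following hold for some $C_0\ge1$ and all large $N$.

- The real function $\sigma_N$ vanishes off a compact set $\Sigma_N\subset[-N^{C_0},N^{C_0}]$, which is a union of intervals of length at least $N^{-C_0}$.
- $\int\sigma_N=N$, the negative part satisfies $\int\sigma_N^-\le C_0$, and $\|\sigma_N\|_{3/2}\le N^{C_0}$.
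- $\zeta_N\ge-C_0\log N$ everywhere, $\zeta_N\le C_0\log N$ on $\Sigma_N$, and $\zeta_N\ge N\log|x|$ for $|x|>N^{C_0}$. The value $+\infty$ is allowed.

The sequence *has profile* $(\rho,\zeta)$ if, for some $\delta\in(0,1)$ and all large $N$,
$$\int_{|x|\le N^\delta}|\sigma_N-\rho|+\sup_{|x|\le N^\delta}|\zeta_N-\zeta|\le N^{-\delta}.\tag{3}$$

**Theorem 4.** For every β > 0 and every profile there is a point process Ξ with the following property. For every tame sequence with that profile, the $N$-particle gas in $Q_N$ converges to Ξ at a polynomial rate. Moreover, Ξ has no fixed atoms, and for large $x$,
$$\mathbb P\Big(\Big|\Xi(0,x]-\int_0^x\rho\Big|>C\log^2x\Big)\le C/x.\tag{4}$$

**Proof of Theorem 1, given Theorem 4.** Define the processes by the profiles (2). Up to a constant, the potential (1) equals $U^{\sigma_N}+\zeta_N$, where
$$\sigma_N=(N-\tau_N)\mu_V+\tau_N\omega,\qquad \zeta_N=(N-\tau_N)\zeta_V-\tau_NG.$$
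In both (a) and (b), $|\tau_N|\le CN^{1/3}$. Just outside an edge $x^*$ we have $\zeta_V'\sim\mp\pi\kappa d^{2k+1/2}$ and $G\sim2\pi\omega_*d^{1/2}$, with relative errors $O(d)$. In the coordinate $z=(x-x^*)/\ell$, the terms of $\sigma_N$ and $\zeta_N$ therefore match those of (2) up to factors $1+O(\ell|z|+N^{-2/3})$. This gives (3) for small δ.

Tameness is immediate in (a). In (b) we must bound the negative parts of $\sigma_N$ and $\zeta_N$. These can occur in only two places.

- Within $C\ell$ of $x^*$. There the mass of $\sigma_N^-$ and the size of $\zeta_N^-$ are bounded, by scaling.
- Within $C|\tau_N|/N$ of a regular edge. There both are $O(|\tau_N|^{3/2}N^{-1/2})=O(1)$.

This proves (a) and (b). By (4) and Borel–Cantelli along $x=2^j$, a sample of Ξ determines $p$ almost surely. This proves (c). ∎

## 3. Rigidity

**Theorem 5.** For a tame sequence there is $C$ such that the following hold for large $N$.

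(i) The one-point intensity is at most $N^Ce^{-\beta\zeta_N(x)}$.

(ii) Let $P(z)=\prod_i(z-x_i)$. With probability at least $1-1/N$,
$$\log|P|-U^{\sigma_N}\le C\log N\ \text{ on }\mathbb C,\qquad \log|P|-U^{\sigma_N}\ge-C\log N\ \text{ on }\{\operatorname{Im}z\ge1/N\},$$
$$\sup_y\Big|\mathcal N_x(y)-\int_{-\infty}^y\sigma_N\Big|\le C\log^2N.$$

**Proof.** The constant $C$ may change from line to line. Suppose $f$ is supported in $[-N^{C_0},N^{C_0}]$ and $\|f\|_{3/2}\le N^C$. Split the integral defining $U^f(z)$ at $|z-y|=N^{-C'}$, with $C'$ large, and use Hölder's inequality on the inner part. This gives
$$|U^f(z)|\le C\|f\|_1\log N+N^{-1}\qquad(|z|\le2N^{C_0}).\tag{5}$$
If $\int f=0$, the bound holds for all $z$.

Let $\mu=N\sigma_N^+/\int\sigma_N^+$ and $U=U^\mu$. Then $\|\mu-\sigma_N\|_1\le2C_0$, so $U=U^{\sigma_N}+O(\log N)$. It suffices to prove the theorem with μ in place of $\sigma_N$.

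Hölder's inequality gives $|U(z)-U(z')|\le CN^{C_0}|z-z'|^{1/3}$. Choose $\eta=N^{-C_1}$, with $C_1\ge C_0$, so small that $U$ varies by at most 1 over distance η, and intervals of length $4N\eta$ have μ-mass at most 1.

*Step 1: weighted polynomials.* For a polynomial $q$ of degree at most $N$, put $\|q\|=\max_{\Sigma_N}|q|e^{-U}$. The function $\log|q|-U$ is subharmonic off $\Sigma_N$ and bounded above at infinity. Hence
$$|q|\le\|q\|e^U\quad\text{on }\mathbb C.\tag{6}$$
In particular $\|P\|\ge1$.

Let $x_0\in\Sigma_N$ attain the maximum. By (6), $|q|\le e|q(x_0)|$ within distance η of $x_0$. Cauchy's estimate then gives $|q|\ge|q(x_0)|/2$ within distance $\eta/12$. This disc contains an interval of $\Sigma_N$ of length $\eta/12$. Dropping the additive constant in $Q_N$, we obtain
$$\int|q|^\beta e^{-\beta Q_N}\ge N^{-C}\|q\|^\beta.\tag{7}$$

*Step 2: resampling one particle.* Label the particles in uniformly random order, and put $P_j=P/(z-x_j)$. Given the other particles, $x_j$ has density $f_j\propto|P_j|^\beta e^{-\beta Q_N}$. By (7) and (6),
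$$f_j\le N^C\big(|P_j|e^{-U}/\|P_j\|\big)^\beta e^{-\beta\zeta_N}\le N^Ce^{-\beta\zeta_N}.\tag{8}$$
This proves (i). It also shows that all $|x_j|\le N^{C_0}$, except with probability $N^{-2}$.

Since $f_j$ is a conditional density,
$$\mathbb P\big(|x_j|\le N^{C_0},\ f_j(x_j)\le N^{-C_0-3}\big)\le2N^{-3}.$$
Combine this with (8) and $\|P\|\le2N^{C_0}\|P_j\|$. With probability at least $1-1/N$,
$$|x_j|\le N^{C_0}\quad\text{and}\quad|P'(x_j)|\ge N^{-C}\|P\|e^{U(x_j)}\qquad\text{for all }j.\tag{9}$$
The rest of the proof is deterministic on this event.

*Step 3: interpolation.* Choose $\gamma_j\in\Sigma_N$ with $\mu(-\infty,\gamma_j]=j$, and let $\Gamma=\prod_{j\le N}(z-\gamma_j)$. The distribution functions of $\sum\delta_{\gamma_j}$ and μ differ by at most 1. Integration by parts gives
$$\big|\log|\Gamma|-U\big|\le C\log N\qquad(\operatorname{Im}z\ge\eta).$$
Let $\Gamma_1=\Gamma/(z-\gamma_N)$. For real $y$ we have $|\Gamma_1(y)|\le|\Gamma_1(y+i\eta)|\le N^Ce^{U(y)}$. Lagrange interpolation and (9) give
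$$\frac{\Gamma_1(z)}{P(z)}=\sum_j\frac{c_j}{z-x_j},\qquad \sum_jc_j=1,\qquad |c_j|=\Big|\frac{\Gamma_1(x_j)}{P'(x_j)}\Big|\le\frac{N^C}{\|P\|}.$$
The last two relations force $\|P\|\le N^C$. By (6), this is the upper bound on $\log|P|$.

Since $\|P\|\ge1$, we also get $|\Gamma/P|\le N^C$ for $\operatorname{Im}z\ge\eta$. This is the lower bound.

*Step 4: counting.* In the upper half-plane let $F(z)=\int\log(z-y)\,d(\mathcal N_x-\mu)(y)$. By Step 3, $|\operatorname{Re}F|\le C\log N$ for $\operatorname{Im}z\ge\eta$. The gradient estimate for harmonic functions gives $|F'(z)|\le C\log N/\operatorname{Im}z$ for $\operatorname{Im}z\ge2\eta$. Also $|F(z)|\le N^C/\operatorname{Im}z$. Integrating vertically,
$$|\operatorname{Im}F(a+2i\eta)|\le C\log^2N\qquad(a\in\mathbb R).$$
Finally,
$$1_{y>a+2N\eta}-\tfrac1N\le\tfrac1\pi\arg(a+2i\eta-y)\le1_{y>a-2N\eta}+\tfrac1N.$$
Integrate these inequalities against $d\mathcal N_x$ and $d\mu$. By the choice of η, the counting bound follows. ∎

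## 4. Local gases and transport

Fix a profile. For a large parameter $L$, put
$$s=L^{4/5},\qquad R=L^2,\qquad A=\log^3L.$$
Let $I=[-R,R]$ for interior type and $I=[-s,R]$ for edge type. We write $f\lesssim g$, or $f=\tilde O(g)$, if $|f|\le(\log L)^Cg$ for large $L$. Here $C$ may depend on β, the profile and $r$.

For a configuration $x$ in $I$, define on all of $\mathbb R$
$$M(y)=\int_{I\cap(-\infty,y]}\rho,\qquad h_x=\mathcal N_x-M,$$
and let $\Omega(B)=\{x:\|h_x\|_\infty\le B\}$.

A *local gas* is a gas confined to $I$, with any fixed number of particles, such that:

- its potential is $Q=U^{\rho1_I}+\zeta+w$, where $w$ is continuous on $I$ and $|w'|\le A/R$ on $I\cap[-R/2,R/2]$;
- $\mathbb P(\Omega(A))\ge1-L^{-2}$.

Sections 4–6 prove the following.

**Proposition 6.** There is $c_1>0$ such that, for any two local gases with the same profile and the same $L$, the laws of their count vectors at $a_0,\dots,a_r\in[-s,s]$ differ by at most $C_rL^{-c_1}$ in total variation.

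We begin with a change of variables that adds a prescribed function to $h$.

**Lemma 7.** Let ψ be smooth and supported in $D\cap\{s\le|y|\le L^{6/5}\}$, with $\psi^{(j)}\lesssim s^{-j}$ for $0\le j\le3$. There is an increasing diffeomorphism $S$ of $\mathbb R$, equal to the identity off $\operatorname{supp}\psi$, with
$$M\circ S=M+\psi,\qquad (S-\mathrm{id})^{(j)}\lesssim s^{-j}\quad(0\le j\le3).$$
Let $T=S^{-1}$ act on every particle. Then $h_{Tx}=h_x\circ S+\psi$.

Let $f$ be the density of a local gas and $f^T$ the density of its image under $T$. If $B\lesssim1$, then uniformly for $x\in\Omega(B)$,
$$f^T(x)=\text{const}\cdot f(x)\exp\Big(-\beta\sum_iU^{\psi'}(x_i)+\tilde O(L^{-2/5})\Big).$$

**Proof.** On $\operatorname{supp}\psi$ define $\xi=S-\mathrm{id}$ by $\int_y^{y+\xi(y)}\rho=\psi(y)$. Since $\rho\ge c$ nearby, there is a solution with $\xi\lesssim1$. Differentiation gives
$$\log S'=\log(1+\psi'/\rho)-\xi\int_0^1(\log\rho)'(y+t\xi)\,dt.$$
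This identity and its first two derivatives give the bounds on $\xi',\xi'',\xi'''$ in turn. The formula for $h_{Tx}$ follows from $\mathcal N_{Tx}=\mathcal N_x\circ S$.

We have $f^T(x)=f(Sx)\prod_iS'(x_i)$. Put
$$\Lambda(y,y')=\log\frac{Sy-Sy'}{y-y'},\qquad \rho_1=\rho1_I+\psi',\qquad h_1=h_x-\psi.$$
Then $\sum_i\delta_{x_i}=\rho_1+dh_1$, and so
$$\sum_{i<j}\Lambda(x_i,x_j)=\frac12\iint\Lambda\,dh_1dh_1+\sum_i\int\Lambda(x_i,y)\rho_1(y)\,dy-\frac12\sum_i\log S'(x_i)+\text{const}.$$
Since $S$ pushes $\rho_1$ forward to $\rho1_I$,
$$\int\Lambda(x_i,y)\rho_1(y)\,dy=U^{\rho1_I}(Sx_i)-U^{\rho1_I}(x_i)-U^{\psi'}(x_i).$$
Also $\zeta\circ S=\zeta$. Therefore
$$\log\frac{f^T(x)}{f(x)}=-\beta\sum_iU^{\psi'}(x_i)+\sum_ig(x_i)+\frac\beta2\iint\Lambda\,dh_1dh_1+\text{const},$$
where $g=(1-\frac\beta2)\log S'-\beta(w\circ S-w)$.

The function $g$ vanishes off $\operatorname{supp}\psi$, and $g'\lesssim s^{-2}$. Hence
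$$\sum_ig(x_i)-\int g\rho=-\int g'h_x\lesssim L^{6/5}s^{-2}=L^{-2/5}.$$

In the double integral, integrate by parts in both variables. We have $h_1\lesssim1$, and $h_1$ vanishes at the left end of $I$. The boundary terms at $R$ are $\tilde O(L^{6/5}/R)$, because $\Lambda(R,R)=0$ and $\partial_y\Lambda(R,y)$ is $O(1/R)$ and supported in $\operatorname{supp}\psi$. The mixed derivative
$$\partial_y\partial_{y'}\Lambda=\frac{S'(y)S'(y')}{(Sy-Sy')^2}-\frac1{(y-y')^2}$$
vanishes unless $y$ or $y'$ lies in $\operatorname{supp}\psi$. By this formula it is $\tilde O(s^{-1}|y-y'|^{-2})$. It is also $\tilde O(s^{-3})$, because $\Lambda=\log\int_0^1S'(ty+(1-t)y')\,dt$. Its $L^1$ norm is therefore $\tilde O(L^{6/5}s^{-2})$. ∎

We will use the operator
$$\mathcal Lu(y)=\mathrm{p.v.}\int\frac{u(y)-u(y')}{(y-y')^2}\,dy',$$
which is $\pi(-d^2/dy^2)^{1/2}$. If $du$ is a compactly supported finite measure, integration by parts gives $(U^{du})'=\mathcal Lu$ wherever $u$ is smooth.

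We need three classical facts (see [25]).

- $\mathcal L\sqrt{y_+}=0$ on $(0,\infty)$.
- $\mathcal L\big[(L^2-y^2)^{-1/2}1_{|y|<L}\big]=0$ on $(-L,L)$.
- Extend a bounded function $g$ on $\{|y|\ge L\}$ to $(-L,L)$ by $\int\Pi(y,y')g(y')\,dy'$, where
$$\Pi(y,y')=\frac1\pi\sqrt{\frac{L^2-y^2}{y'^2-L^2}}\ \frac{1_{|y'|>L}}{|y-y'|}.$$
Then $\mathcal L$ annihilates the extension on $(-L,L)$. This is M. Riesz's Poisson formula, and $\Pi(y,\cdot)$ is a probability density.

Direct differentiation gives $|\partial_y^j\Pi|\le C_j(L-|y|)^{-j}\Pi$.

## 5. Monotone comparison

### 5.1 Windows

Put $i_\pm=\lfloor M(\pm(L-s))\rfloor$, $K=i_+-i_-$ and $H=\lfloor\sqrt L\rfloor$. Choose a shift $m\in\{1,\dots,H\}$ for interior type, and take $m=0$ for edge type. The *window* consists of the $K$ particles with labels $i_-+m<i\le i_++m$. The other particles are *frozen*.

A frozen configuration is *good* if the conditional probability of $\Omega(A)$ is at least $1-1/L$. By Markov's inequality it is good with probability at least $1-1/L$.

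Given a good frozen configuration, the window is confined to an interval $J=(b_-,b_+)$. Since $H+A\ll s$ and $\rho\ge c$ far out, we have $|b_+-(L-s)|\le s/4$. Likewise $|b_-+(L-s)|\le s/4$ for interior type. For edge type, $b_-=-s$.

For interior type define the *phase*
$$\Theta(x)=\int h_x(y)\,\Pi(0,y)\,dy.$$
A good frozen configuration determines Θ, and then $|\Theta|\le A$.

**Lemma 8.** Take two local gases, with shifts $m,\tilde m$ and good frozen configurations. For interior type put $\varepsilon=|(\Theta-m)-(\tilde\Theta-\tilde m)|$. For edge type put $\varepsilon=0$. Then the conditional laws of the count vectors at $a_0,\dots,a_r\in[-s,s]$ differ by $\tilde O(\varepsilon+L^{-1/10})$ in total variation.

### 5.2 Proof of Lemma 8

We may assume $\varepsilon\le1$, so that $|m-\tilde m|\le2A+1$. Complete the two frozen configurations to configurations $x,\tilde x\in\Omega(A)$. Put
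$$g=(h_x-m)-(h_{\tilde x}-\tilde m),\qquad\text{so that }|g|\le5A.$$

*Step 1: a barrier.* For interior type, let $u=-g$ on $\{|y|\ge L\}$, and let
$$u(y)=-\int\Pi(y,y')g(y')\,dy'+20A\sqrt{\frac{Ls}{L^2-y^2}}\qquad(|y|<L).$$
For edge type, let $u(y)=5A\sqrt{(y+2s)_+/L}$. In both cases:

- $\mathcal Lu=0$ on $I\cap(-L,L)$;
- $u\ge5A$ on $D\cap\{L-2s\le|y|<L\}$;
- $u\ge-g$ on $D\cap\{|y|\ge L\}$.

Choose smooth cutoffs $\chi_0,\chi_1$ with values in $[0,1]$ and $j$-th derivatives $O(s^{-j})$. Take $\chi_0=1$ on $[-2s,2s]$ and $\chi_0=0$ off $[-3s,3s]$. Take $\chi_1=1$ for $|y|\le L-s/2$ and $\chi_1=0$ for $|y|\ge L-s/4$. Then
$$\psi=(\chi_1-\chi_0)u$$
satisfies the hypotheses of Lemma 7. Let $S$ and $T$ be the corresponding maps. They fix $[-s,s]$ pointwise.

The function $u$ is small near the origin. Indeed $\sqrt{s/L}=L^{-1/10}$, so $u(0)\lesssim\varepsilon+L^{-1/10}$. For interior type we also have $u^{(j)}\lesssim L^{-j}$ on $[-L/2,L/2]$.

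It follows for both types that $\chi_0u=(\varepsilon+L^{-1/10})f_0(\cdot/s)$, where $f_0\lesssim1$ is supported in $[-3,3]$. The first two derivatives of $f_0$ are $\tilde O(1)$, on $\mathbb R$ for interior type and on $[-3/2,\infty)$ for edge type. Thus $\mathcal Lf_0(t)\lesssim(1+t^2)^{-1}$ whenever $st\in I$.

Define a function $e$ on $I\cap[-L,L]$ by $e'=w'-\tilde w'-\mathcal L(\chi_0u)$. By scaling,
$$\int|e'|\lesssim\varepsilon+L^{-1/10}.\tag{10}$$

*Step 2: the transported gas is pushed further left.* Let $\phi(j)=\min(j,0)+\max(j-K,0)$. Then $\mathcal F=\phi(\mathcal N_x-i_--m)$ is the counting function of the frozen particles, normalized to vanish on $J$. Define $\tilde{\mathcal F}$ in the same way, and put
$$g^T=\mathcal F\circ S-\tilde{\mathcal F},\qquad v=(1-\chi_1)u+g^T.$$
At every point, $g^T=\phi(j)-\phi(\tilde j)$ for integers $j,\tilde j$ with
$$j-\tilde j=(h_x\circ S-m)-(h_{\tilde x}-\tilde m)+\psi\ \ge\ \psi-5A.$$

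We claim that $v\ge0$ on $\mathbb R$. There are four cases; in the first three, $y\in D$.

1. If $|y|\ge L$, then $v=u+g\ge0$.
2. If $L-s/2\le|y|<L$, then $y$ lies on the same side of both $TJ$ and $\tilde J$. So $g^T=j-\tilde j\ge\chi_1u-5A$, and $v\ge u-5A\ge0$.
3. If $L-2s\le|y|<L-s/2$, then $\psi=u\ge5A$. Since φ is nondecreasing, $v=g^T\ge0$.
4. At all remaining points, $v=g^T=0$.

Evaluating $g^T\ge0$ at $\tilde b_\pm$ gives
$$Tb_-\le\tilde b_-,\qquad Tb_+\le\tilde b_+.\tag{11}$$
(For edge type the first relation is an equality.) Also $v=0$ on $TJ\cap\tilde J$, so $\mathcal Lv\le0$ there.

Define potentials on $TJ$ and on $\tilde J$ by
$$W=Q+U^{\psi'}-U^{d(\mathcal F\circ S)},\qquad \tilde W=\tilde Q-U^{d\tilde{\mathcal F}}.$$
Since $\psi-g^T=u-\chi_0u-v$, on $TJ\cap\tilde J$ we have
$$(W-\tilde W)'=w'-\tilde w'+\mathcal L(\psi-g^T)=e'-\mathcal Lv\ \ge\ e'.\tag{12}$$

*Step 3: restriction to a lattice.* Let $z^0$ be the window part of $x$, and let $B=\|\psi\|_\infty+5A$. Let $\mathcal B$ be the set of increasing $K$-tuples $z$ with $\|\mathcal N_z-\mathcal N_{z^0}\|_\infty\le B$. This set is closed under the coordinatewise minimum ∧ and maximum ∨.

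The counting function of a window is $\mathcal N-i_--m$, truncated to $[0,K]$. So the transported first window and the second window each lie in $\mathcal B$ with conditional probability at least $1-1/L$.

If $z\in\mathcal B\cap(TJ)^K$, then $z$ together with the transported frozen particles lies in $\Omega(3B)$, so Lemma 7 applies to it. Moreover,
$$\Big|\sum_ie(z_i)-\sum_ie(z_i^0)\Big|\le B\int|e'|.$$
By Lemma 7 and (10), the conditional law of the transported first window is within $\tilde O(\varepsilon+L^{-1/10})$, in total variation, of the law with density
$$f_1\propto1_{\mathcal B}\,\Delta(z)^\beta\prod_i\varphi_1(z_i),\qquad \varphi_1=1_{TJ}\exp(-\beta(W-e)).$$
The conditional law of the second window is within $1/L$ of the law with density
$$f_2\propto1_{\mathcal B}\,\Delta(z)^\beta\prod_i\varphi_2(z_i),\qquad \varphi_2=1_{\tilde J}\exp(-\beta\tilde W).$$

*Step 4: domination.* We use the Holley–Preston inequality [26, 27]. It states that if two probability densities on $\mathbb R^K$ satisfy
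$$f_1(z\wedge z')f_2(z\vee z')\ge f_1(z)f_2(z')\qquad\text{for all }z,z',$$
then $\int Ff_1\ge\int Ff_2$ for every bounded, coordinatewise nonincreasing $F$.

We check the hypothesis factor by factor. It holds for $1_{\mathcal B}$, since $\mathcal B$ is a lattice.

For the one-particle factors, the only nontrivial case is $z_i>z_i'$ with $z_i\in TJ$ and $z_i'\in\tilde J$. By (11), both points then lie in $TJ\cap\tilde J$. There $\varphi_1/\varphi_2$ is nonincreasing by (12), which is what is needed.

For a factor of Δ, the only nontrivial case is, up to symmetry, $z_i<z_i'<z_j'<z_j$. It follows from
$$(z_j'-z_i)(z_j-z_i')-(z_j-z_i)(z_j'-z_i')=(z_i'-z_i)(z_j-z_j')\ge0.$$

Let $Z=(\mathcal N_z(a_j))_{0\le j\le r}$, where $z$ is the window. This vector is nonincreasing in $z$, and $T$ does not change it. So for every $\mathbf n\in\mathbb Z^{r+1}$ the two conditional laws satisfy
$$\mathbb P(Z\ge\mathbf n)\ge\tilde{\mathbb P}(Z\ge\mathbf n)-\tilde O(\varepsilon+L^{-1/10}).$$
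Exchanging the two gases gives the opposite inequality.

By inclusion–exclusion, the probabilities of $\{Z=\mathbf n\}$ agree up to an error of the same order. On $\mathcal B$, the vector $Z$ takes at most $(2B+1)^{r+1}\lesssim1$ values. Finally, the count vector consists of the successive differences of $Z$. ∎

Averaging over frozen configurations proves Proposition 6 for edge type.

## 6. The phase is equidistributed

**Lemma 9.** There is $c_2\in(0,1/10)$ such that, for every local gas of interior type and every interval $E\subset[0,1)$,
$$\big|\mathbb P(\Theta\bmod1\in E)-|E|\big|\le CL^{-2c_2}.$$

**Proof.** Fix a smooth function $\chi:\mathbb R\to[0,1]$, supported in $(4/5,6/5)$ and equal to 1 on $[1,11/10]$. Put $\psi_0(y)=\chi(\log|y|/\log L)$, and define
$$Y(x)=\beta\int h_x\,\mathcal L\psi_0,\qquad \varsigma=\beta\int\psi_0\,\mathcal L\psi_0=\frac\beta2\iint\frac{(\psi_0(y)-\psi_0(y'))^2}{(y-y')^2}\,dy\,dy'.$$
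Since $\psi_0$ is even, the double integral is at most four times its part over $y,y'>0$. In logarithmic coordinates this gives
$$0\le\varsigma\le\frac{2\beta\|\chi'\|_2^2}{\log L}\int\frac{t^2\,dt}{4\sinh^2(t/2)}\le\frac C{\log L}.\tag{13}$$
The function $\psi_0$ is a sum of $O(\log L)$ dyadic bumps at scales at least of order $s$. Hence $\|\mathcal L\psi_0\|_1\lesssim1$ and $\|(\mathcal L\psi_0)'\|_1\lesssim1/s$.

Apply Lemma 7 with $\psi=t\psi_0$ and $t=L^{-1/20}$. Let $\mathbb E'$ denote expectation conditioned on $\Omega(A+1)$. On that event $Y\lesssim1$. Put $\bar Y=Y-\mathbb E'Y$.

Both the gas and its image give $\Omega(A+1)$ probability at least $1-L^{-2}$. Integration by parts gives $\beta\sum_iU^{\psi_0'}(x_i)=\text{const}-Y(x)$. So for every function $F$ with $|F|\le1$,
$$\mathbb E'F(Tx)=\frac{\mathbb E'[Fe^{tY}]}{\mathbb E'e^{tY}}+\tilde O(L^{-2/5})=\mathbb E'F+t\,\mathbb E'[F\bar Y]+\tilde O(t^2).\tag{14}$$

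Next we compute how $T$ changes Θ and $Y$. If $g$ is integrable with total variation $\operatorname{Var}g$, then on $\Omega(A+1)$,
$$\int(h_x\circ S-h_x)\,g=\int h_x\big((g\circ T)T'-g\big)\lesssim s^{-1}\|g\|_1+\operatorname{Var}g.$$
Apply this to $g=\mathcal L\psi_0$, and to $g=\Pi(0,\cdot)1_{|y|>L+1}$, which has variation $O(L^{-1/2})$. The omitted part of $\Pi(0,\cdot)$ has mass $O(L^{-1/2})$. Also $\int\psi_0\,\Pi(0,\cdot)=1-O(L^{-1/10})$. Therefore
$$\Theta(Tx)=\Theta(x)+t+\tilde O(t^2),\qquad Y(Tx)=Y(x)+t\varsigma+\tilde O(t^2).\tag{15}$$

Take $F=\exp(i\theta\Theta+i\lambda\bar Y)$, where $\theta=2\pi j$ for an integer $1\le j\le L^{1/100}$, and $|\lambda|\le\log L$. Put $\Phi(\lambda)=\mathbb E'F$. By (15),
$$\mathbb E'F(Tx)=\big(1+it(\theta+\lambda\varsigma)\big)\Phi(\lambda)+\tilde O(\theta^2t^2).$$
Comparing this with (14) gives
$$\Phi'(\lambda)=i\,\mathbb E'[F\bar Y]=-(\theta+\lambda\varsigma)\Phi(\lambda)+\tilde O(L^{-3/100}).$$
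By (13), there is $c\in(0,1)$ such that $\theta+\lambda\varsigma\ge1$ for $-c\log L\le\lambda\le0$. Integrate over this interval and use $|\Phi|\le1$. We get
$$|\mathbb E'e^{2\pi ij\Theta}|=|\Phi(0)|\le L^{-c}+\tilde O(L^{-3/100}).$$
The Erdős–Turán inequality bounds the discrepancy by $C\big(1/n+\sum_{j\le n}|\mathbb E'e^{2\pi ij\Theta}|/j\big)$. Take $n=\lfloor L^{1/100}\rfloor$. Removing the conditioning costs $O(L^{-2})$. ∎

**Proof of Proposition 6 for interior type.** Choose $m$ uniformly in $\{1,\dots,H\}$, independently of the gas. Put $\varepsilon_0=1/\lceil L^{c_2}\rceil$, and divide $\mathbb R$ into bins $[j\varepsilon_0,(j+1)\varepsilon_0)$. For a bin $E\subset[-H+A+1,-A-2]$, Lemma 9 gives
$$\mathbb P(\Theta-m\in E,\ |\Theta|\le A)=\frac1H\,\mathbb P(\Theta\in E+\mathbb Z,\ |\Theta|\le A)=\frac{\varepsilon_0}H\big(1+O(L^{-c_2})\big).$$
These bins have total length $H-O(A)$, and the same estimate holds for the second gas. So the laws of the bins containing $\Theta-m$ and $\tilde\Theta-\tilde m$ differ by $O(L^{-c_2})$ in total variation.

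We can therefore couple the shifts and frozen configurations so that, with probability $1-O(L^{-c_2})$, both configurations are good and $\varepsilon\le\varepsilon_0$. Apply Lemma 8 and average. ∎

## 7. Proofs of Theorem 4 and Corollary 3

### 7.1 Reduction to local gases

Take a tame sequence with the given profile. Let α > 0 be small, and let $N^{\alpha/2}\le L\le N^\alpha$. Then $A\gg\log^2N$.

Let $\mathcal G$ be the event in Theorem 5(ii). For edge type, require also that there be no particle in $[-R,-s]$. By Theorem 5(i) and (3), this extra condition fails with probability at most $N^Ce^{-cs}$. Thus $\mathbb P(\mathcal G)\ge1-2/N$.

Condition on all particles outside $I$. Except with probability $2N^{-1/2}$, the conditional probability of $\mathcal G$ is at least $1-N^{-1/2}$. Fix such an outside configuration. Then $I$ contains at most $L^C$ particles, where $C$ depends only on the profile. Up to a constant, their potential is
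$$U^{\sigma_N1_{[-R,R]}}+\zeta_N+w,\qquad w(y)=-\int_{|y'|>R}\log|y-y'|\,\big(d\mathcal N_x(y')-\sigma_N(y')\,dy'\big).$$
Rigidity and integration by parts give $|w'|\le C\log^2N/R\le A/R$ on $[-R/2,R/2]$.

By (3) and (5), replacing the first two terms by $U^{\rho1_I}+\zeta$ changes the potential by $O(N^{-\delta/2})$. For small α, this changes the conditional law by $O(L^{-3})$ in total variation. On $\mathcal G$, the particles in $I$ form a configuration in $\Omega(A)$. So the modified law is a local gas.

We conclude that the law of the particles in $I$ is within $O(L^{-3})$ of a mixture of local gases.

### 7.2 Construction of the limit

Every profile has a tame *model sequence*. Choose $R_N$ with $\int_{-R_N}^{R_N}\rho=N$, so that $N^c\le R_N\le CN$. Put $\sigma_N=\rho1_{[-R_N,R_N]}$. Let $\zeta_N=\zeta$ on $[-R_N,R_N]$ and $\zeta_N=+\infty$ elsewhere.

Compare the $N$-th gas of any tame sequence having this profile with the $N'$-th model gas, where $N\le N'\le2N$. Take $L=N^\alpha$. By §7.1 and Proposition 6, there is $c\in(0,1)$ such that their count vectors differ by at most $C_rN^{-c}$ in total variation, uniformly in $|a_j|\le N^c$.

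Apply this first to the model sequence itself, and sum over $N,2N,4N,\dots$. The law of each count vector converges, with error $C_rN^{-c}$. In particular the point processes are tight.

The limiting laws are continuous in $(a_j)$, being locally uniform limits of continuous functions. So every subsequential limit has no fixed atoms, and its count vectors have these laws. This determines a unique limit Ξ. The comparison above then gives convergence at a polynomial rate for every tame sequence with the same profile.

For (4), apply Theorem 5 to the model gas with $N=\lceil x^{1/c}\rceil$. This completes the proof of Theorem 4. ∎

### 7.3 Proof of Corollary 3

Let $\Xi=\Xi^{\rm edge}_{\beta,x^{2k+1}}$ and $\gamma=2k+3/2$. Apply Theorem 5(i) to the model sequence, and then Theorem 4. Whenever $2x\le N^c$,
$$\mathbb P\big(\Xi(-2x,-x]\ge1\big)\le N^Cxe^{-cx^\gamma}+CN^{-c}.$$
For large $x$, choose $N=\lceil\exp(c'x^\gamma)\rceil$ with $c'$ small, and sum over dyadic intervals. Since Ξ is nonempty by (4), it has a lowest point $\lambda_{\beta,k}$, with the stated tail bound.

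By Theorem 5(i), the probability that $\Xi_N$ has a point left of $-N^c$ tends to zero. Convergence of the counts in $(-N^c,a]$ then gives $(x_1-x^*)/\ell\to\lambda_{\beta,k}$ in law.

Now fix $f\in C_c^\infty(0,\infty)$ with $\|f\|_2=1$. The lowest eigenvalue of $\mathcal S_{\beta,k}$ is at most $\langle f,\mathcal S_{\beta,k}f\rangle$, which is a nondegenerate Gaussian variable. So for large $x$, that eigenvalue is at most $-x$ with probability at least $e^{-Cx^2}$.

For $k\ge1$ we have γ > 2, so this eigenvalue is not an increasing affine image of $\lambda_{\beta,k}$ in law. Both laws are nondegenerate. By the convergence of types theorem, no other centering and positive scaling of $x_1$ can converge to it. ∎

## 8. The birth of a cut: proof of Theorem 2

Work in the original coordinates. Take $\sigma_N=N\mu_V$ and $\zeta_N=N\zeta_V-\tau_NV/2$. This sequence is tame, and $\zeta_N\ge\frac N2\zeta_V-C\log N$.

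### Part (a)

Fix a small ε > 0, and let $B_N=\{y\in\mathbb R:|y-x^*|\le\ell\log N\}$. With probability tending to one, the event in Theorem 5(ii) holds and, by Theorem 5(i), every particle within $2\varepsilon$ of $x^*$ lies in $B_N$. Call these particles $y_1,\dots,y_m$.

The function $\log|P|-U^{\sigma_N}-\sum_i\log|z-y_i|$ is harmonic for $|z-x^*|<2\varepsilon$. Bound it above on the circle $|z-x^*|=\varepsilon$ and below at $z=x^*+i\ell$, using Theorem 5(ii). The maximum principle gives
$$-C\log N\le C\log N+m\log(2/\varepsilon)+m\log(2\ell\log N).$$
Hence $m$ is at most a constant $m_0$.

Now condition on the particles outside $B_N$. Those inside feel the potential $N\zeta_V+w$, where $|w'|\le C\log^2N$ by rigidity and integration by parts. In the coordinate $z=(y-x^*)/\ell$, this potential is $z^{2\nu}/2+\text{const}+o(1)$, uniformly for $|z|\le\log N$. Since $m\le m_0$, part (a) follows.

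### Part (b)

Let $\mathcal A$ be a small closed neighbourhood of Σ. By Theorem 5(i), all particles lie in $\mathcal A\cup B_N$ with probability tending to one.

On $\mathcal A$ the potential is one-cut regular, so Shcherbina's expansion [28, Theorem 1(i), (iii)] applies. In our normalization it says that, uniformly for real $f$ with $\|f\|_{C^6(\mathcal A)}=O(\log n)$,
$$\begin{aligned}\log\frac1{n!}\int_{\mathcal A^n}\Delta^\beta e^{-\beta\sum_j(nV/2-f)(x_j)}dx={}&\beta n^2\mathcal E+\Big(\frac\beta2-1\Big)n\log n+c'n+c''\log n\\&+\beta n\mu_V(f)+\mathfrak m(f)+\frac\beta2\mathfrak q(f,f)+O(1).\end{aligned}\tag{16}$$
Here $\mathcal E=\frac12\mu_V(U^{\mu_V}-V)$, and $\mathfrak m$ is a fixed bounded linear functional. The bounded symmetric form $\mathfrak q$ is $\mathfrak q(f,g)=\int f\,d\dot\mu_g$, where $\dot\mu_g$ is the signed measure on Σ of mass zero with $U^{\dot\mu_g}=-g+\text{const}$ on Σ. In particular $\dot\mu_{V/2}=\omega-\mu_V$.

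Place $m\le m_0$ particles at $y_1,\dots,y_m\in B_N$. Integrate out the others using (16), with
$$n=N-m,\qquad f=\sum_if_{y_i}+\tfrac12\tau_NV,\qquad f_y=\log|\cdot-y|-V/2.$$
Divide by the weight of the configurations with $m=0$. The terms proportional to $\beta N$ and to $\beta\tau_N$ simplify by the identities
$$-2\mathcal E+\mu_V(f_y)-\tfrac12V(y)=-\zeta_V(y),$$
$$\tfrac12V(y)-\tfrac12\mu_V(V)+\mathfrak q(f_y,V/2)=\zeta_V(y)+G(y).$$
Both follow from $V/2=U^{\mu_V}+\zeta_V+c_V$. The relative weight of $y_1,\dots,y_m$ is therefore
$$e^{O(1)}\,N^{m(1-\beta/2)}\,\Delta(y)^\beta\prod_i\exp\big(-\beta(N-\tau_N)\zeta_V(y_i)+\beta\tau_NG(y_i)\big).$$
Its integral over $B_N^m$ is
$$\ell^{\,m+\beta m(m-1)/2}\,N^{m(1-\beta/2)+\beta m\tau G(x^*)+o(1)}=N^{\frac\beta{4\nu}\left(u_*^2-(m-u_*)^2\right)+o(1)}.$$
We may enlarge $m_0$ so that $m_0>u_*+1$. Every $m\le m_0$ that does not minimize $|m-u_*|$ then has probability tending to zero. ∎

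## References

1. M. Y. Mo, *The Riemann–Hilbert approach to double scaling limit of random matrix eigenvalues near the "birth of a cut" transition*, arXiv:0711.3208.
2. P. Deift, T. Kriecherbauer, K. McLaughlin, *New results on the equilibrium measure for logarithmic potentials in the presence of an external field*, J. Approx. Theory 95 (1998).
3. A. Kuijlaars, K. McLaughlin, *Generic behavior of the density of states in random matrix theory and equilibrium problems in the presence of real analytic external fields*, Comm. Pure Appl. Math. 53 (2000).
4. B. Eynard, *Universal distribution of random matrix eigenvalues near the "birth of a cut" transition*, arXiv:math-ph/0605064.
5. T. Claeys, *The birth of a cut in unitary random matrix ensembles*, arXiv:0711.2609.
6. M. Bertola, S. Y. Lee, *First colonization of a spectral outpost in random matrix theory*, arXiv:0711.3625.
7. P. Bleher, A. Its, *Double scaling limit in the random matrix model: the Riemann–Hilbert approach*, Comm. Pure Appl. Math. 56 (2003).
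8. T. Claeys, A. Kuijlaars, *Universality of the double scaling limit in random matrix models*, Comm. Pure Appl. Math. 59 (2006).
9. T. Claeys, M. Vanlessen, *Universality of a double scaling limit near singular edge points in random matrix models*, Comm. Math. Phys. 273 (2007).
10. T. Claeys, A. Its, I. Krasovsky, *Higher-order analogues of the Tracy–Widom distribution and the Painlevé II hierarchy*, Comm. Pure Appl. Math. 63 (2010).
11. B. Valkó, B. Virág, *Continuum limits of random matrices and the Brownian carousel*, Invent. Math. 177 (2009).
12. J. Ramírez, B. Rider, B. Virág, *Beta ensembles, stochastic Airy spectrum, and a diffusion*, J. Amer. Math. Soc. 24 (2011).
13. P. Bourgade, L. Erdős, H.-T. Yau, *Universality of general β-ensembles*, Duke Math. J. 163 (2014); *Edge universality of beta ensembles*, arXiv:1306.5728.
14. M. Shcherbina, *Change of variables as a method to study general β-models: bulk universality*, J. Math. Phys. 55 (2014).
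15. F. Bekerman, A. Figalli, A. Guionnet, *Transport maps for β-matrix models and universality*, Comm. Math. Phys. 338 (2015).
16. M. Krishnapur, B. Rider, B. Virág, *Universality of the stochastic Airy operator*, arXiv:1306.4832.
17. F. Bekerman, *Transport maps for β-matrix models in the multi-cut regime*, arXiv:1512.00302.
18. Y. Li, *Rigidity of eigenvalues for β ensemble in multi-cut regime*, arXiv:1611.06603.
19. P. Bourgade, K. Mody, M. Pain, *Optimal local law and central limit theorem for β-ensembles*, arXiv:2103.06841.
20. P. Bourgade, J. Huang, *Loop equations characterize random matrix statistics*, arXiv:2607.07617.
21. F. Bekerman, T. Leblé, S. Serfaty, *CLT for fluctuations of β-ensembles with general potential*, arXiv:1706.09663.
22. C. Fan, A. Guionnet, Y. Song, A. Wang, *Convergence of eigenvalues to the support of the limiting measure in critical β matrix models*, arXiv:1402.1796.
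23. Y. Ameur, *Repulsion in low temperature β-ensembles*, Comm. Math. Phys. 359 (2018).
24. H.-P. Blatt, *On the distribution of simple zeros of polynomials*, J. Approx. Theory 69 (1992).
25. N. S. Landkof, *Foundations of Modern Potential Theory*, Springer, 1972.
26. C. Preston, *A generalization of the FKG inequalities*, Comm. Math. Phys. 36 (1974).
27. S. Karlin, Y. Rinott, *Classes of orderings of measures and related correlation inequalities I*, J. Multivariate Anal. 10 (1980).
28. M. Shcherbina, *Fluctuations of linear eigenvalue statistics of β matrix models in the multi-cut regime*, arXiv:1205.7062.
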